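\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\rk}{\mathrm{rk}\,}

\begin{document}
\title[Equilibrium states of H\"older cocycles]{Equilibrium states and maximising measures for H\"older matrix cocycles without fibre-bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\begin{abstract}
We prove that the singular value potential of a H\"older continuous matrix cocycle over a subshift of finite type has only finitely many ergodic equilibrium states. No fibre-bunching, irreducibility or invertibility is required. For invertible cocycles over irreducible one-sided shifts, and hence for every transitive $C^{1+\alpha}$ repeller, we bound their number in terms of the dimension alone and show that they have full support. This answers the nonlinear form of a question of K\"aenm\"aki which Bochi and Morris settled for affine systems. We also show that the Lyapunov-maximising measures of every H\"older cocycle are characterised by their supports, as Bochi and Garibaldi proved under a bunching hypothesis. The proofs replace the cocycle by a finite tuple of quasi-compact weighted shift operators.
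\end{abstract}

\section{Introduction and principal results}

Let $\cI$ be a finite alphabet, let $\sigma$ be the left shift on $\Sigma:=\cI^\Z$, and let $X\subseteq\Sigma$ be a nonempty subshift of finite type. A \emph{H\"older cocycle} on $X$ is a function $A\colon X\to M_d(\R)$ for which there exist $C>0$ and $\theta\in(0,1)$ such that $\|A(z)-A(z')\|\leq C\theta^m$ whenever $m\geq0$ and $z_i=z'_i$ for all $|i|<m$. We write $A^n(z):=A(\sigma^{n-1}z)\cdots A(z)$ and use Euclidean operator norms. The top Lyapunov exponent of an invariant probability measure $\mu$ is
\[\Lambda(A,\mu):=\inf_{n\geq1}\frac1n\int\log\|A^n\|\,d\mu\in[-\infty,\infty).\]
Given H\"older cocycles $A_1,\ldots,A_k$ of dimensions $d_1,\ldots,d_k$ and real numbers $s_1,\ldots,s_k>0$, we call $\mu$ an \emph{equilibrium state} if it attains the supremum
\begin{equation}\label{eq:P}
P:=\sup_\mu\Big(h(\mu)+\sum_{j=1}^ks_j\Lambda(A_j,\mu)\Big),
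\end{equation}
where $h$ denotes entropy. We always assume $P>-\infty$, which is automatic for invertible cocycles. Each summand is upper semicontinuous and respects ergodic decompositions, so the equilibrium states form a nonempty compact convex set whose extreme points are ergodic.

For non-vanishing scalar cocycles and irreducible $X$ the equilibrium state is unique \cite{Bo75}. The motivation for higher dimensions comes from dimension theory. If $A$ is invertible with Lyapunov exponents $\lambda_1\geq\cdots\geq\lambda_d$, and $t_1\geq\cdots\geq t_d$ are real, then
\begin{equation}\label{eq:svf}
\sum_{i=1}^dt_i\lambda_i(A,\mu)=\sum_{i=1}^{d-1}(t_i-t_{i+1})\Lambda(\wedge^iA,\mu)+\Lambda(|\det A|^{t_d},\mu),
\end{equation}
which has the form allowed in \eqref{eq:P} once terms with zero coefficient are omitted. This family contains Falconer's singular value potential, whose pressure provides the standard upper bound for the dimension of a self-affine set or a non-conformal repeller \cite{Fa88,Fa94,CPZ19}. Its equilibrium states, studied by A. K\"aenm\"aki in \cite{Ka04}, are the natural candidates for measures of full dimension. They need not be unique, and K\"aenm\"aki asked whether the ergodic ones are finite in number. For affine systems with $k=1$ this was shown by D.-J. Feng and K\"aenm\"aki \cite{FK11}, and the general affine case is covered by the following result of \cite{BM18}:

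\begin{theorem}[Bochi--Morris]\label{th:bm}
Suppose that $X=\Sigma$ and that each $A_j(z)$ is invertible and depends only on $z_0$. Then the number of ergodic equilibrium states is bounded in terms of $d_1,\ldots,d_k$, and each of them has full support.
\end{theorem}

The derivative of a nonlinear system is H\"older continuous but not locally constant. Here the finiteness results known to us for non-dominated cocycles assume \emph{fibre-bunching}: the distortion $\|A^n\|\cdot\|(A^n)^{-1}\|$ must grow at a smaller exponential rate than $\theta^{-n}$. K. Park \cite{Pa20} proved uniqueness for fibre-bunched cocycles which also satisfy pinching and twisting conditions, and C. Butler and Park \cite{BP21} treated all fibre-bunched cocycles of dimension two. Bunching supplies holonomies, which allow the cocycle to be handled much as if it were locally constant. It fails for strongly non-conformal repellers, and without it Lyapunov exponents can be discontinuous functions of the cocycle \cite{BV17}. For general H\"older cocycles the variational principle is available \cite{CFH08}, as is the continuity of the pressure \cite{CPZ19}, but as far as we know the finiteness question has remained open even in dimension two.

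A similar gap exists at zero temperature. Put $\beta(A):=\sup_\mu\Lambda(A,\mu)$, and call a measure \emph{maximising} if it attains this supremum. The \emph{subordination principle} \cite{Bou01} asserts that the maximising measures are exactly the invariant measures carried by some closed set. I.\,D. Morris \cite{Mo13} proved it for cocycles depending only on $z_0$, and J. Bochi and E. Garibaldi \cite{BG19} proved it for H\"older cocycles under a fibre-bunching hypothesis; see also \cite{Boc18}.

We resolve both problems using a construction which resembles one in \cite{Mo15}. In that article Morris, following L. Gurvits \cite{Gu95}, replaced matrices by weighted shift operators. The norm of a product of such operators is a supremum of products of weights, taken over an auxiliary position variable. A finite set of operators can therefore store an infinite amount of dynamical information, and Morris used this to construct a pair for which subordination fails. We use analogous operators to obtain positive results. The position variable will be a past together with a future, and the weight will be the cocycle itself. Every H\"older cocycle is in this way converted into an operator cocycle depending only on $z_0$, with no need for holonomies. H\"older continuity makes the resulting operators quasi-compact, and this excludes the behaviour found in \cite{Mo15}. Our main result is:

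\begin{theorem}\label{th:finite}
For all H\"older cocycles $A_1,\ldots,A_k$ on a subshift of finite type, and all $s_1,\ldots,s_k>0$ such that $P>-\infty$, there are only finitely many ergodic equilibrium states.
\end{theorem}

We call a cocycle \emph{one-sided} if it depends only on the co-ordinates $z_i$ with $i\geq0$. This is the case which arises from repellers, and in it both conclusions of Theorem \ref{th:bm} persist:

\begin{theorem}\label{th:onesided}
Suppose in addition that $X$ is irreducible and that each $A_j$ is one-sided and invertible. Then there are at most $\prod_{j=1}^k(2^{d_j}-1)$ ergodic equilibrium states, and each has support equal to $X$.
\end{theorem}

In particular, passing to a proper closed invariant subset of $X$ strictly lowers the supremum \eqref{eq:P}. We do not claim that the bound is sharp, and we do not know whether Theorem \ref{th:onesided} holds for two-sided cocycles. At zero temperature we obtain:

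\begin{theorem}\label{th:mather}
Let $A$ be a H\"older cocycle on a subshift of finite type $X$, with $\beta(A)>-\infty$. There is a nonempty closed invariant set $Z\subseteq X$ such that:
\begin{enumerate}[(i)]
\item an invariant measure $\mu$ is maximising if and only if $\mu(Z)=1$;
\item $\frac1n\log\|A^n(z)\|\to\beta(A)$ uniformly for $z\in Z$.
\end{enumerate}
\end{theorem}

These statements pass to smooth dynamics through Markov partitions. By a \emph{repeller} we mean a compact, locally maximal invariant set on which the map is uniformly expanding.

\begin{corollary}\label{co:smooth}
Let $T$ be a $C^{1+\alpha}$ map of a $d$-dimensional manifold. Let $J$ be either a transitive repeller or, if $T$ is a diffeomorphism, a basic hyperbolic set. For any $t_1\geq\cdots\geq t_d$, only finitely many ergodic measures on $J$ maximise $h(\mu)+\sum_it_i\lambda_i(DT,\mu)$. For a repeller their number is bounded in terms of $d$ and they all have support $J$. In both cases the measures on $J$ which maximise $\lambda_1(DT,\mu)$ are exactly those carried by a certain compact invariant subset of $J$.
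\end{corollary}

In \S\ref{se:reduction} we construct the operators and list their properties. In \S\ref{se:observations} we attach an invariant subspace to each ergodic measure with simple top exponent, and show that only finitely many subspaces can arise from equilibrium states or from maximising measures. Theorem \ref{th:finite} is proved in \S\ref{se:finite} by showing that each subspace accounts for at most one equilibrium state. This division of the proof resembles the use of homoclinic classes by J. Buzzi, S. Crovisier and O. Sarig \cite{BCS22}. The remaining results are proved in \S\ref{se:onesided}--\ref{se:smooth}, and \S\ref{se:estimate} contains the one technical estimate on which the construction rests.

\section{Reduction to weighted shift operators}\label{se:reduction}

We first remove $X$ from the problem. Choose $r$ such that $X$ is determined by its words of length $r+1$. Extend each cocycle entrywise to a H\"older function on $\Sigma$, and multiply the extension by the indicator of the event that $z_0\cdots z_r$ occurs in $X$. A one-sided cocycle can be given a one-sided extension. Every measure with $\mu(X)<1$ now has exponent $-\infty$, so the equilibrium states and maximising measures are unchanged. From now on all cocycles are defined on $\Sigma$.

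We write $|w|$ for the length of a word $w$, $[w]$ for the corresponding cylinder at the origin, and $z[a,b)$ for the word $z_a\cdots z_{b-1}$. If $L=(L_a)_{a\in\cI}$ is a tuple of bounded operators on a real Banach space and $w=w_0\cdots w_{n-1}$, we put $L_w:=L_{w_{n-1}}\cdots L_{w_0}$. The empty word gives the identity. A subspace is \emph{invariant} if every $L_a$ maps it into itself. Let $\|S\|_\ess$ denote the distance from $S$ to the operators of finite rank, which is a submultiplicative quantity, and define
\begin{align*}
\Lambda(L,\mu)&:=\inf_{n\geq1}\frac1n\int\log\|L_{z[0,n)}\|\,d\mu(z),\\
\Lambda_\ess(L,\mu)&:=\inf_{n\geq1}\frac1n\int\log\|L_{z[0,n)}\|_\ess\,d\mu(z).
\end{align*}
Both infima are limits and respect ergodic decompositions. We use Kingman's subadditive ergodic theorem freely, for $\sigma$ and for $\sigma^{-1}$. We also use its semi-uniform counterpart, due to Schreiber and to Sturman and Stark, in the form given in the appendix of \cite{Mo13}: if $\chi_n\colon\Sigma\to[-\infty,\infty)$ is a subadditive sequence of upper semicontinuous functions, then
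\begin{equation}\label{eq:uniform}
\lim_{n\to\infty}\frac1n\sup_z\chi_n(z)=\sup_\mu\inf_{n\geq1}\frac1n\int\chi_n\,d\mu.
\end{equation}

We call $L$ \emph{quasi-compact} if there is $c>0$ such that $\Lambda_\ess(L,\mu)\leq\Lambda(L,\mu)-c$ for every ergodic, and hence every invariant, measure $\mu$. We call an ergodic measure $\mu$ \emph{simple} for $L$ if $\Lambda(L,\mu)>-\infty$ and there is $\gamma>0$ with the following property: for $\mu$-a.e. $z$ and all large $n$, and for both $w=z[0,n)$ and $w=z[-n,0)$, the operator $L_w/\|L_w\|$ is within $e^{-\gamma n}$ of an operator of rank one.

Now let $A$ be a H\"older cocycle of dimension $d$ with parameter $\theta$, and put $\tau:=\theta^{1/4}$. Write $\Sigma=\Sigma^-\times\Sigma^+$, where $\Sigma^-$ carries the negative co-ordinates, and denote points by $x.y$. The component of $z$ in $\Sigma^+$ is $z^+$. Give each of $\Sigma^\pm$ the metric $\varrho$ for which two distinct points are at distance $\tau^m$ if they share exactly $m$ consecutive symbols next to the origin. On spaces of Lipschitz functions we use the sum of the supremum norm and the Lipschitz constant. Let $F$ be the space of Lipschitz functions from $\Sigma^-$ to row vectors of length $d$, and let $E:=\Lip(\Sigma^+,F^*)$. For $a\in\cI$ define the weighted shift $L_a$ on $E$ by
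\[\langle L_a\xi(y),f\rangle:=\big\langle\xi(ay),\,x\mapsto f(xa)A(x.ay)\big\rangle\qquad(\xi\in E,\ y\in\Sigma^+,\ f\in F).\]
By induction, for every word $w$ of length $n$,
\begin{equation}\label{eq:Lw}
\langle L_w\xi(y),f\rangle=\big\langle\xi(wy),\,x\mapsto f(xw)A^n(x.wy)\big\rangle.
\end{equation}
The space $E$ is a symbolic version of the anisotropic spaces of \cite{BKL02}, and the operators $L_a$ are the individual branches of a transfer operator. Fix $x^*\in\Sigma^-$, and define $\pi_y\colon E\to\R^d$ and $\iota\colon\R^d\to E$ by
\[\zeta\,\pi_y\xi:=\langle\xi(y),\zeta\rangle\ \text{ for constant rows }\zeta,\qquad\langle(\iota v)(y),f\rangle:=f(x^*)v.\]
These maps are contractions, $\pi_y\iota$ is the identity, and $y\mapsto\pi_y$ is norm-continuous. Finally let $\omega(w):=\sup_{z\in[w]}\|A^{|w|}(z)\|$. The proof of the next lemma is postponed to \S\ref{se:estimate}.

\begin{lemma}\label{le:estimate}
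The operators $L_a$ are bounded, and for each $\lambda\in\R$ there is $C>0$ such that the following holds. Let $z\in\Sigma$, $n\geq1$, $w:=z[0,n)$ and $p:=\lfloor n/3\rfloor$. Let $M\geq1$ satisfy $\omega(w')\leq Me^{\lambda|w'|}$ for every subword $w'$ of $w$. Then
\[\omega(w)\leq\|L_w\|\leq CM^2e^{\lambda n},\]
and there are linear maps $\cQ\colon E\to\R^d$ and $\cR\colon\R^d\to E$ such that
\[\|\cR\|\,\|\cQ\|\leq CM^4e^{\lambda(n-p)},\qquad\|L_w-\cR A^p(\sigma^pz)\cQ\|\leq CM^4e^{\lambda n}\theta^{p/2}.\]
If $A$ is one-sided then $\cQ=A^p(z)\pi_{z^+}$.
\end{lemma}

Given cocycles $A_1,\ldots,A_k$, let $L^{(j)}$ be the tuple just constructed from $A_j$, acting on $E_j$. We define $L_a:=L_a^{(1)}\otimes\cdots\otimes L_a^{(k)}$ on the projective tensor product $E$ of the spaces $E_j$, and we let $\pi_y$ and $\iota$ be the corresponding tensor products. We call $L$ the \emph{model} of $A_1,\ldots,A_k$. When $d=1$ we interpret $\lambda_2$ as $-\infty$.

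\begin{proposition}\label{pr:model}
The model has the following properties.
\begin{enumerate}[(i)]
\item $\|L_w\|=\prod_j\|L_w^{(j)}\|$, and $\Lambda(L^{(j)},\mu)=\Lambda(A_j,\mu)$ for all invariant $\mu$.
\item $L$ is quasi-compact.
\item If $\mu$ is ergodic and $\lambda_1(A_j,\mu)>\lambda_2(A_j,\mu)$ for all $j$, then $\mu$ is simple for $L$.
\item Suppose that every $A_j$ is one-sided, and put $B:=A_1\otimes\cdots\otimes A_k$. Then $\pi_yL_w=B^{|w|}(wy)\pi_{wy}$. Moreover, if $\mu$ is ergodic and $\Lambda(L,\mu)>-\infty$, then for $\mu$-a.e. $z$
\[\lim_{n\to\infty}\frac{\|L_{z[0,n)}(1-\iota\pi_{z^+})\|}{\|L_{z[0,n)}\|}=0.\]
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $k=1$. Let $\mu$ be ergodic and let $\lambda>\Lambda(A,\mu)$. Choose $N$ and a locally constant real function $\varphi\geq\frac1N\log\|A^N\|$ with $\int\varphi\,d\mu<\lambda$. Cutting a product into blocks of length $N$, and averaging over the $N$ possible offsets, gives $\log\|A^m\|\leq\sum_{i<m}\varphi\circ\sigma^i+C$ for all $m$. Since $\varphi$ is locally constant it follows that $\log\omega(z[a,b))\leq\sum_{i=a}^{b-1}\varphi(\sigma^iz)+C'$. By Birkhoff's theorem, for $\mu$-a.e. $z$ we therefore have
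\begin{equation}\label{eq:tempered}
\omega(z[a,b))\leq e^{\lambda(b-a)+o(n)}\quad\text{uniformly in }-n\leq a\leq b\leq n.
\end{equation}
Lemma \ref{le:estimate} thus applies to both $z$ and $\sigma^{-n}z$ with $M=e^{o(n)}$. Letting $\lambda$ decrease to $\Lambda(A,\mu)$ along a sequence, we obtain $\Lambda(L,\mu)=\Lambda(A,\mu)$ and $\Lambda_\ess(L,\mu)\leq\Lambda(L,\mu)+\frac16\log\theta$. This proves (ii), and (i) follows by ergodic decomposition.

For (iii), fix $\lambda'$ with $\frac12\Lambda(\wedge^2A,\mu)<\lambda'<\Lambda(A,\mu)$. A matrix $D$ lies within $\|\wedge^2D\|^{1/2}$ of a matrix of rank at most one. By \eqref{eq:tempered} applied to $\wedge^2A$, the matrix between $\cR$ and $\cQ$ in Lemma \ref{le:estimate} is therefore within $e^{\lambda'p+o(n)}$ of such a matrix. Hence for $w=z[0,n)$ and $w=z[-n,0)$ the distance from $L_w$ to the operators of rank at most one is bounded by
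\[e^{\lambda n+o(n)}\big(\theta^{n/6}+e^{-(\lambda-\lambda')n/3}\big).\]
Since $\|L_w\|=e^{n\Lambda(A,\mu)+o(n)}$, we obtain (iii) by taking $\lambda$ close to $\Lambda(A,\mu)$. The identity in (iv) is \eqref{eq:Lw} for constant $f$. The limit in (iv) follows from the same estimates, because $\cQ(1-\iota\pi_{z^+})=0$.

For general $k$, recall that operator norms multiply on projective tensor products, and that a tensor product of operators of finite rank, or of rank one, is again of that type. This gives (i) and (iii). Expanding a difference of tensor products as a telescoping sum gives
\[\|L_w\|_\ess\leq2^k\sum_j\|L_w^{(j)}\|_\ess\prod_{i\neq j}\|L_w^{(i)}\|,\]
which proves (ii). The same expansion applied to $1-\iota\pi_{z^+}$ proves (iv).
\end{proof}

\section{Some preliminary observations}\label{se:observations}

In this section $L$ is any tuple of bounded operators on a Banach space $E$. We write $N_w:=L_w/\|L_w\|$ when $L_w\neq0$, and $v\otimes u$ for the operator $\xi\mapsto u(\xi)v$. The first lemma adapts a standard argument from the proof of the multiplicative ergodic theorem; compare \cite{Ru82}.

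\begin{lemma}\label{le:anchor}
Let $\mu$ be simple for $L$. There exist unit vectors $v\in E$ and $u\in E^*$, with $u(v)\neq0$, which have the following property. For each $\varepsilon>0$ there are a Borel set $G$ with $\mu(G)>0$ and an integer $n_0$ such that
\begin{equation}\label{eq:anchor}
\min_\pm\|N_{z[0,n)}\pm v\otimes u\|<\varepsilon\quad\text{whenever }n\geq n_0\text{ and }z\in G\cap\sigma^{-n}G.
\end{equation}
\end{lemma}

\begin{proof}
For each word $w$ with $L_w\neq0$, choose unit vectors $p_w\in E$ and $q_w\in E^*$ which minimise $\|N_w-p_w\otimes q_w\|$ to within $2^{-|w|}$. After decreasing $\gamma$, this quantity is $O(e^{-\gamma n})$ for $w=z[0,n)$ and $w=z[-n,0)$, for $\mu$-a.e. $z$.

Let $w=z[0,n)$ and $w'=z[0,n+1)$. Then $N_{w'}=c_nL_{z_n}N_w$, where $c_n=\|L_w\|/\|L_{w'}\|=e^{o(n)}$. Hence
\[p_{w'}\otimes q_{w'}=(c_nL_{z_n}p_w)\otimes q_w+O(e^{-\gamma n/2}).\]
Composing with a norming functional of $p_{w'}$ shows that $q_{w'}$ is within $O(e^{-\gamma n/2})$ of a multiple of $q_w$, and hence of $\pm q_w$. So, modulo sign, $q_{z[0,n)}$ converges at rate $O(e^{-\gamma n/2})$ to a unit vector $q(z)$. Similarly $N_{z[-n-1,0)}=e^{o(n)}N_{z[-n,0)}L_{z_{-n-1}}$. Evaluating at a unit vector on which $q_{z[-n-1,0)}$ is at least $\frac12$, we find that $p_{z[-n,0)}$ converges modulo sign at the same rate to a unit vector $p(z)$.

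At a point where $q(z)(p(z))=0$ we have $\|N_{z[0,n)}N_{z[-n,0)}\|=O(e^{-\gamma n/2})$, and so
\[\limsup_{n\to\infty}\frac1{2n}\log\|L_{z[-n,n)}\|\leq\Lambda(L,\mu)-\frac\gamma4.\]
By stationarity $\frac1{2n}\log\|L_{z[-n,n)}\|$ converges to $\Lambda(L,\mu)$ in probability. Thus $q(z)(p(z))\neq0$ almost everywhere.

The map $z\mapsto(\pm p(z),\pm q(z))$ is an almost everywhere limit of locally constant maps, so its distribution is carried by a separable set. We may therefore choose $(\pm v,\pm u)$ in the support of that distribution with $u(v)\neq0$. By Egorov's theorem there is a set $G$ of positive measure on which $p$ and $q$ are within $\varepsilon/4$ of $\pm v$ and $\pm u$, and on which all the preceding convergences are uniform. Let $z\in G\cap\sigma^{-n}G$ with $n$ large, and put $w:=z[0,n)=(\sigma^nz)[-n,0)$. Then $N_w$ is close to $p_w\otimes q_w$, $q_w$ is close to $\pm q(z)$, and $p_w$ is close to $\pm p(\sigma^nz)$. This gives \eqref{eq:anchor}.
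\end{proof}

For each simple $\mu$ we fix such a pair $(v_\mu,u_\mu)$. Note that \eqref{eq:anchor} remains true if $G$ is made smaller or $n_0$ larger. Define two closed invariant subspaces by
\[V_\mu:=\overline{\mathrm{span}}\{L_wv_\mu\colon w\text{ a word}\},\qquad U_\mu:=\bigcap_w\ker(u_\mu\circ L_w).\]
We have $V_\mu\not\subseteq U_\mu$, since $u_\mu(v_\mu)\neq0$.

\begin{lemma}\label{le:subspaces}
Let $\mu$ be simple for $L$, and let $W$ be a closed invariant subspace.
\begin{enumerate}[(i)]
\item Either $W\subseteq U_\mu$ or $V_\mu\subseteq W$.
\item If $V_\mu\subseteq W$, and $W'\subseteq W\cap U_\mu$ is closed and invariant, then the tuple $\bar L$ induced on $W/W'$ satisfies $\Lambda(\bar L,\mu)=\Lambda(L,\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:anchor} and Poincar\'e recurrence, $v_\mu\otimes u_\mu$ is a norm limit of multiples of products $L_w$, so it preserves $W$. If $W\not\subseteq U_\mu$ then $u_\mu$ does not vanish on $W$. Hence $v_\mu\in W$, which proves (i).

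In (ii) we have $\|L_w\|\geq\|\bar L_w\|\geq|u_\mu(L_wv_\mu)|$. Take $\varepsilon:=u_\mu(v_\mu)^2/2$ in \eqref{eq:anchor}. For a.e. $z\in G$ we then have $\|\bar L_{z[0,n)}\|\geq\varepsilon\|L_{z[0,n)}\|$ for infinitely many $n$, and (ii) follows from Kingman's theorem.
\end{proof}

The next result is where quasi-compactness first enters.

\begin{proposition}\label{pr:classes}
Let $L$ be quasi-compact, and let $\cK$ be a weak-* compact set of invariant measures on which $\Lambda(L,\cdot)$ is finite and continuous. Then as $\mu$ ranges over the simple measures in $\cK$, the space $V_\mu$ takes only finitely many values.
\end{proposition}

\begin{proof}
Suppose that $\mu_n\in\cK$ are simple and that the spaces $V_n:=V_{\mu_n}$ are distinct. Write $U_n:=U_{\mu_n}$. By Lemma \ref{le:subspaces}(i), for $m\neq n$ at least one of the inclusions $V_m\subseteq U_n$ and $V_n\subseteq U_m$ holds. By Ramsey's theorem and compactness we may pass to a subsequence such that $\mu_n\to\mu\in\cK$ and $V_m\subseteq U_n$ whenever $m\prec n$, where $\prec$ is either the usual order on the indices or its reverse. Put
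\[W_n':=\overline{\sum_{m\prec n}V_m},\qquad W_n:=\overline{V_n+W_n'},\]
and let $\bar L^n$ be the tuple induced on $W_n/W_n'$. Then $W_n'\subseteq U_n$, and $W_m\subseteq W_n'$ for $m\prec n$.

We claim that $\limsup_n\|\bar L^n_w\|\leq2\|L_w\|_\ess$ for every word $w$. Suppose that $\|\bar L^n_w\|>r$ for infinitely many $n$. For each such $n$ choose $\xi_n$ in the unit ball of $W_n$ with $\mathrm{dist}(L_w\xi_n,W_n')>r$. If $m\prec n$ then $L_w\xi_m\in W_n'$, so the vectors $L_w\xi_n$ are $r$-separated. Comparing $L_w$ with an operator of finite rank gives $r\leq2\|L_w\|_\ess$, as claimed.

By Lemma \ref{le:subspaces}(ii), for every $N\geq1$ and $\delta>0$, and all large enough $n$,
\[\Lambda(L,\mu_n)=\Lambda(\bar L^n,\mu_n)\leq\frac1N\sum_{|w|=N}\mu_n([w])\log\big(2\|L_w\|_\ess+\delta\big).\]
Let $n\to\infty$, then $\delta\to0$, and finally $N\to\infty$. We obtain $\Lambda(L,\mu)\leq\Lambda_\ess(L,\mu)$, which contradicts quasi-compactness because $\Lambda(L,\mu)$ is finite.
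\end{proof}

\section{Proof of Theorem \ref{th:finite}}\label{se:finite}

Multiplying $A_1$ by $e^{-P/s_1}$, we may assume that $P=0$. Let $L$ be the model of $A_1,\ldots,A_k$. We will deduce the theorem from the following result, whose final assertion will be needed in \S\ref{se:onesided}.

\begin{proposition}\label{pr:linked}
Let $\mu$ and $\mu'$ be equilibrium states which are simple for $L$. Suppose that $b$ and $b'$ are words such that $u_{\mu'}(L_bv_\mu)\neq0$ and $u_\mu(L_{b'}v_{\mu'})\neq0$. Then $\mu=\mu'$ and $\mu([b])>0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:finite}, assuming Proposition \ref{pr:linked}]
Let $\mu$ be an ergodic equilibrium state, and let $\ell_j$ be the multiplicity of the top exponent of $A_j$ with respect to $\mu$. For every invariant $\nu$ we have $\Lambda(\wedge^{\ell_j}A_j,\nu)\leq\ell_j\Lambda(A_j,\nu)$, with equality when $\nu=\mu$. Hence $\mu$ is also an equilibrium state for the cocycles $\wedge^{\ell_j}A_j$ with coefficients $s_j/\ell_j$. For these cocycles the supremum is again $0$, and $\lambda_1>\lambda_2$ with respect to $\mu$. There are only finitely many choices of $(\ell_1,\ldots,\ell_k)$. By Proposition \ref{pr:model}(iii) it therefore suffices to show, for arbitrary $A_1,\ldots,A_k$, that only finitely many equilibrium states are simple for the model $L$.

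Let $\cK$ be the set of all equilibrium states. On $\cK$ the upper semicontinuous functions $h$ and $s_j\Lambda(A_j,\cdot)$ have constant sum, so each of them is finite and continuous there. The same is then true of $\Lambda(L,\cdot)=\sum_j\Lambda(A_j,\cdot)$. By Proposition \ref{pr:classes}, the simple equilibrium states give rise to only finitely many spaces $V_\mu$. If $V_\mu=V_{\mu'}$ then $V_\mu\not\subseteq U_{\mu'}$ and $V_{\mu'}\not\subseteq U_\mu$. So words $b$ and $b'$ as in Proposition \ref{pr:linked} exist, and $\mu=\mu'$.
\end{proof}

To prove the proposition we use the submultiplicative function
\[\Phi(w):=\prod_{j=1}^k\|L^{(j)}_w\|^{s_j}.\]
By Proposition \ref{pr:model}(i) and the subadditive variational principle \cite{CFH08},
\begin{equation}\label{eq:vp}
\lim_{n\to\infty}\frac1n\log\sum_{|w|=n}\Phi(w)=P=0.
\end{equation}
Put $s:=\max_js_j$. If $w=w^1\cdots w^r$ is a concatenation of words with $L_{w^i}\neq0$, then each of the ratios $\|L^{(j)}_w\|/\prod_i\|L^{(j)}_{w^i}\|$ is at most $1$, and therefore
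\begin{equation}\label{eq:defect}
\frac{\Phi(w)}{\prod_i\Phi(w^i)}\geq\left(\frac{\|L_w\|}{\prod_i\|L_{w^i}\|}\right)^s.
\end{equation}
Thus the single tuple $L$ controls the loss incurred by concatenation in all $k$ factors.

Our argument is a counting argument in the spirit of Bowen \cite{Bo74}. Since we have no uniform upper bound for the sums in \eqref{eq:vp}, we replace the usual Gibbs estimate by an averaged one.

\begin{lemma}\label{le:abel}
Let $\mu$ be an ergodic equilibrium state and let $\mu(G)>0$. Let $a_n$ be the sum of $\Phi(w)$ over the distinct words $w=z[0,n)$ with $z\in G\cap\sigma^{-n}G$. Then
\[\liminf_{t\uparrow1}\,(1-t)\sum_{n\geq1}a_nt^n>0.\]
\end{lemma}

\begin{proof}
Let $\psi(z)$ be minus the logarithm of the conditional probability of the symbol $z_0$ given $(z_i)_{i<0}$, so that $\int\psi\,d\mu=h(\mu)$. Write $\psi_n:=\sum_{i<n}\psi\circ\sigma^i$. The functions $\mu([z[0,n)])e^{\psi_n(z)}$ form a non-negative supermartingale for the $\sigma$-algebras generated by $(z_i)_{i<n}$, and so their supremum over $n$ is finite almost everywhere. Shrinking $G$ can only decrease $a_n$, so we may assume that this supremum is at most $K$ on $G$. Then
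\[a_n\geq\int_{G\cap\sigma^{-n}G}\frac{\Phi(z[0,n))}{\mu([z[0,n)])}\,d\mu(z)\geq\frac1K\int_{G\cap\sigma^{-n}G}\Phi(z[0,n))e^{\psi_n(z)}\,d\mu(z).\]
Let $\mu_G$ be the normalised restriction of $\mu$ to $G$, and let $T_r(z)$ be the time of the $r$th return of $z$ to $G$. By Kac's formula $\int T_r\,d\mu_G=r/\mu(G)$. The functions
\[\chi_r(z):=\log\Phi(z[0,T_r(z)))+\psi_{T_r(z)}(z)\]
are subadditive over the first return map, which is ergodic, and $\chi_1^+$ is integrable. Since $\mu$ is an equilibrium state and $P=0$, we have $\chi_r/r\to0$ almost everywhere. Kingman's theorem therefore gives $\int\chi_r\,d\mu_G\geq0$ for every $r$. By Jensen's inequality,
\[\sum_{n\geq1}a_nt^n\geq\frac{\mu(G)}K\sum_{r\geq1}\int e^{\chi_r}t^{T_r}\,d\mu_G\geq\frac{\mu(G)}K\sum_{r\geq1}t^{r/\mu(G)},\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:linked}]
Write $(v,u)$ and $(v',u')$ for the pairs attached to $\mu$ and $\mu'$, and put
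\[\kappa:=\min\{|u'(L_bv)|,|u(L_{b'}v')|\},\qquad K:=\max\{1,\|L_b\|,\|L_{b'}\|\}.\]
Apply Lemma \ref{le:anchor} to both measures with $\varepsilon:=\kappa^2/(8K^2)$, obtaining sets $G$, $G'$ and a common $n_0\geq1$. Let $\cG$ be the set of words $z[0,n)$ with $n\geq n_0$ and $z\in G\cap\sigma^{-n}G$, and define $\cG'$ from $G'$ in the same way. Suppose that the conclusion is false.

We first show that, after shrinking $G$, $G'$ and increasing $n_0$, every word has at most $m:=|b|+n_0$ factorisations of the form $gbg'$ with $g\in\cG$ and $g'\in\cG'$. It is enough to exclude an equation $gbg'=\tilde gb\tilde g'$ with $|\tilde g|\geq|g|+m$. If $\mu([b])=0$, we shrink $G$ into the support of $\mu$. Then no word of $\cG$ contains $b$, whereas $\tilde g$ would have to. If $\mu\neq\mu'$, we choose a word $c$ with $\eta:=\frac13|\mu([c])-\mu'([c])|>0$. By the theorems of Birkhoff and Egorov we can arrange that, for all $n\geq n_0$, the frequency of $c$ in $z[-n,0)$ is within $\eta$ of $\mu([c])$ for $z\in G$, and its frequency in $z[0,n)$ is within $\eta$ of $\mu'([c])$ for $z\in G'$. The equation would produce a word of length at least $n_0$ which is both a suffix of $\tilde g$ and a prefix of $g'$, and this is impossible.

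Next we show that such words can be concatenated at bounded cost. Suppose that $\xi\neq0$ and $|u(\xi)|\geq\frac\kappa{4K}\|\xi\|$, and let $g\in\cG$. By \eqref{eq:anchor} we have $N_g\xi=\pm u(\xi)(v+\zeta)$ with $\|\zeta\|\leq\kappa/(2K)\leq\frac12$. The vector $\xi':=L_bN_g\xi$ therefore satisfies
\[|u'(\xi')|\geq\frac\kappa2|u(\xi)|,\qquad\|\xi'\|\leq2K|u(\xi)|,\]
and in particular $|u'(\xi')|\geq\frac\kappa{4K}\|\xi'\|$. The same holds with primed and unprimed objects exchanged. We iterate, starting from $\xi:=L_{b'}v'$, for which $|u(\xi)|\geq\kappa$ and $\|\xi\|\leq K$. For $w=g_1bg_1'b'\cdots g_rbg_r'b'$ with $g_i\in\cG$ and $g_i'\in\cG'$, this gives
\[\|L_w\|\geq\frac\kappa K\Big(\frac\kappa2\Big)^{2r}\prod_{i=1}^r\|L_{g_i}\|\,\|L_{g_i'}\|.\]
By \eqref{eq:defect} it follows that
\begin{equation}\label{eq:concat}
\Phi(w)\geq\delta^r\prod_{i=1}^r\Phi(g_i)\Phi(g_i'),\qquad\text{where }\delta:=\Big(\frac\kappa{2K}\Big)^{3s}\Phi(b)\Phi(b')>0.
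\end{equation}

Let $a_n$ and $a_n'$ be the sums of $\Phi$ over the words of length $n$ in $\cG$ and $\cG'$ respectively, and put $c_n:=\sum_ia_ia'_{n-i}$. Fix $n$, and sum \eqref{eq:concat} over all choices with $|g_i|+|g_i'|=n$ for each $i$. Each word $w$ arises at most $m^r$ times, so
\[\sum_{|w|=r(n+|b|+|b'|)}\Phi(w)\geq(\delta c_n/m)^r.\]
Letting $r\to\infty$ and using \eqref{eq:vp}, we find that $c_n\leq m/\delta$ for every $n$. Consequently
\[\Big(\sum_na_nt^n\Big)\Big(\sum_na_n't^n\Big)\leq\frac m{\delta(1-t)}\qquad(0<t<1).\]
Omitting the terms with $n<n_0$ does not affect the conclusion of Lemma \ref{le:abel}. So the left-hand side is at least a positive multiple of $(1-t)^{-2}$ as $t\uparrow1$, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{th:onesided}}\label{se:onesided}

Exterior powers of one-sided invertible cocycles are one-sided and invertible. Moreover
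\[\sum_{\ell_1,\ldots,\ell_k\geq1}\ \prod_{j=1}^k\binom{d_j}{\ell_j}=\prod_{j=1}^k(2^{d_j}-1).\]
By the reduction made in \S\ref{se:finite}, it therefore suffices to show that at most $d:=d_1\cdots d_k$ equilibrium states are simple for the model $L$, and that each of them has full support. Let $X^+$ be the projection of $X$ to $\Sigma^+$. The cocycle $B$ of Proposition \ref{pr:model}(iv) has dimension $d$ and is invertible on $X^+$.

\begin{lemma}\label{le:rank}
For every invariant subspace $W\subseteq E$, closed or not, $\dim\pi_yW$ takes the same value $\rk W$ at all $y\in X^+$. If $\mu$ is simple for $L$, and $W'\subseteq W$ are invariant subspaces such that $u_\mu$ vanishes on $W'$ but not on $W$, then $\rk W'<\rk W$.
\end{lemma}

\begin{proof}
If $wy\in X^+$ then $B^{|w|}(wy)\pi_{wy}W=\pi_yL_wW\subseteq\pi_yW$, so $\dim\pi_yW\geq\dim\pi_{wy}W$. The function $y\mapsto\dim\pi_yW$ is lower semicontinuous, so it attains its maximum over $X^+$ on a nonempty relatively open set. By irreducibility, for every $y\in X^+$ there is $w$ such that $wy$ lies in that set. This proves the first assertion.

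Given $\varepsilon>0$, take $G$ as in Lemma \ref{le:anchor}. Choose $z\in G\cap X$ which returns to $G$ infinitely often and satisfies the limit in Proposition \ref{pr:model}(iv). Passing to the limit along the return times gives
\[\|u_\mu(1-\iota\pi_{z^+})\|=\|(v_\mu\otimes u_\mu)(1-\iota\pi_{z^+})\|\leq2\varepsilon.\]
Since $X^+$ is compact and $\pi_y$ is continuous in $y$, there is $y\in X^+$ with $u_\mu=u_\mu\iota\pi_y$. The functional $u_\mu\iota$ then vanishes on $\pi_yW'$ but not on $\pi_yW$, and the second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:onesided}]
Let $\mu_1,\ldots,\mu_r$ be the simple equilibrium states. We saw in \S\ref{se:finite} that the spaces $V_{\mu_i}$ are distinct, so we may number them in such a way that $V_{\mu_j}\not\subseteq V_{\mu_i}$ for $i<j$. By Lemma \ref{le:subspaces}(i) we then have $V_{\mu_i}\subseteq U_{\mu_j}$ for $i<j$. Put $W_0:=\{0\}$ and $W_j:=V_{\mu_1}+\cdots+V_{\mu_j}$. The functional $u_{\mu_j}$ vanishes on $W_{j-1}$ but not on $W_j$. By Lemma \ref{le:rank} the ranks of the $W_j$ increase strictly, so $r\leq d$.

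Now let $\mu$ be a simple equilibrium state and let $c$ be a word which occurs in $X$. Let $W$ be the linear span of all the vectors $L_bv_\mu$, and let $W'$ be the span of those for which $b$ contains $c$. Both spaces are invariant, and $L_cW\subseteq W'\subseteq W$. Choose $y$ with $cy\in X^+$. Then $\pi_yW'\supseteq B^{|c|}(cy)\pi_{cy}W$, and so $\rk W'=\rk W$. By Lemma \ref{le:rank}, $u_\mu$ does not vanish on $W'$. Thus $u_\mu(L_bv_\mu)\neq0$ for some word $b$ containing $c$. Proposition \ref{pr:linked}, with $\mu'=\mu$ and $b'$ empty, gives $\mu([b])>0$. Hence $\mu([c])>0$, as required.
\end{proof}

\section{Proof of Theorem \ref{th:mather}}\label{se:mather}

For matrices, the proof in \cite{Mo13} reduces to irreducible sets, whose normalised products are bounded. We need the corresponding boundedness statement for operators. It is essentially due to Yu.\,V. Turovskii and V.\,S. Shulman \cite{Tu99,ST00}, and we include a proof.

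\begin{lemma}\label{le:bounded}
Let $S=(S_a)_{a\in\cI}$ be a tuple of bounded operators on a Banach space $Y$ which has no closed invariant subspace other than $\{0\}$ and $Y$. Suppose that $\limsup_n\max_{|w|=n}\|S_w\|^{1/n}\leq1$. Suppose also that for each $\varepsilon>0$ there is $m$ such that, whenever $|w|=m$, the image of the unit ball under $S_w$ is covered by finitely many sets of diameter at most $\varepsilon$. Then $\sup_w\|S_w\|<\infty$.
\end{lemma}

\begin{proof}
Suppose not, and let $t_n\uparrow1$ with $0<t_n<1$. The numbers $M_n:=\sup_wt_n^{|w|}\|S_w\|$ are finite and tend to infinity. Define a seminorm by
\[\mathfrak p(\xi):=\limsup_{n\to\infty}M_n^{-1}\sup_wt_n^{|w|}\|S_w\xi\|.\]
It satisfies $\mathfrak p(\xi)\leq\|\xi\|$ and $\mathfrak p(S_a\xi)\leq\mathfrak p(\xi)$, so its kernel is closed and invariant. Choose words $w_n$ and unit vectors $\xi_n$ such that $\eta_n:=M_n^{-1}t_n^{|w_n|}S_{w_n}\xi_n$ has norm at least $\frac12$. Necessarily $|w_n|\to\infty$.

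For each $m$ and all large $n$, the vector $\eta_n$ lies in the image of the unit ball under a product of length $m$. Hence $(\eta_n)$ is totally bounded and has a limit point $\eta\neq0$. Since $\mathfrak p(\eta_n)\leq M_n^{-1}$, we have $\mathfrak p(\eta)=0$.

On the other hand, take $m$ corresponding to $\varepsilon=\frac14$ and write $w_n=w_n'w_n''$ with $|w_n'|=m$. There is a vector $\zeta$ such that $\|S_{w_n'}\xi_n-\zeta\|\leq\frac14$ for infinitely many $n$. For these $n$ we have $t_n^{|w_n''|}\|S_{w_n''}\zeta\|\geq M_n/2-M_n/4$, so $\mathfrak p(\zeta)\geq\frac14$. The kernel of $\mathfrak p$ is therefore neither $\{0\}$ nor $Y$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mather}]
We may assume that $\beta(A)=0$. Let $\mathcal E_\ell$ be the set of ergodic maximising measures whose top exponent has multiplicity $\ell$. At least one of these sets is nonempty, by upper semicontinuity and ergodic decomposition. Fix $\ell$ with $\mathcal E_\ell\neq\emptyset$, put $B:=\wedge^\ell A$, and let $L$ be the model of the single cocycle $B$. Then $\beta(B)=0$, and each $\mu\in\mathcal E_\ell$ is maximising for $B$ and simple for $L$. Applying Proposition \ref{pr:classes} to the compact set of maximising measures of $B$, we see that $V_\mu$ takes only finitely many values on $\mathcal E_\ell$.

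By Lemma \ref{le:subspaces}(i), $V_\mu\cap U_\mu$ is the largest proper closed invariant subspace of $V_\mu$. The tuple $S$ induced on $V_\mu/(V_\mu\cap U_\mu)$ therefore depends only on $V_\mu$ and has no nontrivial closed invariant subspace. By \eqref{eq:uniform} and Proposition \ref{pr:model},
\[\lim_{n\to\infty}\max_{|w|=n}\|L_w\|^{1/n}=1,\qquad\lim_{n\to\infty}\max_{|w|=n}\|L_w\|_\ess=0.\]
Each vector in the unit ball of the quotient lifts to a vector of norm at most $2$. So if $\|L_w\|_\ess<\varepsilon$, the image of that ball under $S_w$ is covered by finitely many sets of diameter at most $5\varepsilon$. Lemma \ref{le:bounded} now gives $\|S_w\|\leq K$ for all $w$. As only finitely many quotients occur, $K$ can be taken independent of $\mu\in\mathcal E_\ell$.

The norm $\|\xi\|_*:=\sup_w\|S_w\xi\|$ lies between $\|\xi\|$ and $K\|\xi\|$, and it makes each $S_a$ a contraction. By Lemma \ref{le:subspaces}(ii),
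\[0=\Lambda(S,\mu)\leq\frac1n\sum_{|w|=n}\mu([w])\log\|S_w\|_*\leq0\]
for every $n$. Hence $\|S_w\|_*=1$, and consequently $\|L_w\|\geq1/K$, whenever $\mu([w])>0$. Every measure in $\mathcal E_\ell$ is therefore carried by the closed invariant set
\[Z_\ell:=\{z\in\Sigma\colon\|L_{z[a,b)}\|\geq1/K\text{ for all }a<b\}.\]

Let $\theta$ be the H\"older parameter of $B$, and let $\lambda>0$ be so small that $e^{3\lambda}\theta^{1/2}<1$. By \eqref{eq:uniform}, the hypothesis of Lemma \ref{le:estimate} holds for $B$ with a single constant $M$ for all words. Applying the lemma to $\sigma^{-p}z$ with $n=3p$, we obtain for all $z\in Z_\ell$ and $p\geq1$
\[1/K\leq CM^4\big(e^{3\lambda p}\theta^{p/2}+e^{2\lambda p}\|B^p(z)\|\big).\]
Thus $\|A^p(z)\|^\ell\geq\|B^p(z)\|\geq e^{-3\lambda p}$ for all $z\in Z_\ell$ once $p$ is large. Since $\lambda$ can be arbitrarily small, and the opposite bound is given by \eqref{eq:uniform}, we conclude that $\frac1p\log\|A^p\|\to0$ uniformly on $Z_\ell$. In particular $A$ does not vanish on $Z_\ell$, so $Z_\ell\subseteq X$.

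Let $Z$ be the union of these finitely many sets $Z_\ell$. It satisfies (ii), and hence every invariant measure carried by $Z$ is maximising. Conversely, almost every ergodic component of a maximising measure belongs to some $\mathcal E_\ell$, so every maximising measure is carried by $Z$.
\end{proof}

\section{Proof of Corollary \ref{co:smooth}}\label{se:smooth}

A Markov partition gives a H\"older, surjective, bounded-to-one semiconjugacy from an irreducible subshift of finite type onto $J$; see \cite{Bo75,Ru78}. For a repeller the subshift is one-sided, and we identify its invariant measures with those of its two-sided extension. The semiconjugacy preserves the entropy of every invariant measure, and every ergodic measure on $J$ has an ergodic lift.

The pull-back of the tangent bundle has H\"older frames over small cylinders. Since cylinders are clopen, these frames turn $DT$ into an invertible H\"older cocycle with the same Lyapunov exponents, and this cocycle is one-sided for a repeller. By \eqref{eq:svf}, each ergodic measure on $J$ which maximises $h+\sum_it_i\lambda_i$ is the image of an ergodic equilibrium state. The first two assertions thus follow from Theorems \ref{th:finite} and \ref{th:onesided}. For the last, take the image in $J$ of the set $Z$ given by Theorem \ref{th:mather}. Every maximising measure on $J$ lifts to a measure carried by $Z$, and every invariant measure on the image of $Z$ is maximising by Theorem \ref{th:mather}(ii). \qed

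\section{Proof of Lemma \ref{le:estimate}}\label{se:estimate}

Replacing $A$ by $e^{-\lambda}A$ multiplies $L_w$ by $e^{-\lambda|w|}$, so we may assume that $\lambda=0$. Below, $C$ denotes a constant which depends only on $A$ and may change from line to line.

We begin with a bound for operators of the form \eqref{eq:Lw}. Say that a kernel $K\colon\Sigma^-\times\Sigma^+\to M_d(\R)$ has \emph{size} at most $S$ if $\|K\|\leq S$ everywhere and
\[\|K(x,y)-K(x',y')\|\leq S\max\{\varrho(x,x'),\varrho(y,y')\}^2\]
for all $x,x',y,y'$. In that case, pairing the terms in the two possible ways gives
\begin{align*}
\|K(x,y)-K(x',y)-K(x,y')+K(x',y')\|&\leq2S\min\{\varrho(x,x'),\varrho(y,y')\}^2\\
&\leq2S\varrho(x,x')\varrho(y,y').
\end{align*}
So $y\mapsto K(\cdot,y)$ is a Lipschitz map into $\Lip(\Sigma^-,M_d(\R))$ with norm at most $5S$. By the product rule it follows that
\begin{equation}\label{eq:trilinear}
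\big\|y\mapsto\langle\eta(y),\phi K(\cdot,y)\rangle\big\|_{\Lip}\leq5S\|\eta\|\,\|\phi\|\qquad(\eta\in E,\ \phi\in F).
\end{equation}
The norm of $\xi\in E$ is at most twice the supremum of $\|y\mapsto\langle\xi(y),f\rangle\|_{\Lip}$ over unit vectors $f\in F$. Also, the functions $y\mapsto\xi(wy)$ and $x\mapsto f(xw)$ have norms at most $\|\xi\|$ and $\|f\|$. Hence
\[\langle H_K\xi(y),f\rangle:=\langle\xi(wy),f(\cdot\,w)K(\cdot,y)\rangle\]
defines an operator on $E$ with $\|H_K\|\leq10S$. By \eqref{eq:Lw} we have $L_w=H_{K_w}$, where $K_w(x,y):=A^n(x.wy)$.

Next we estimate the dependence of a product on distant co-ordinates. Let $0\leq a\leq b\leq n$ and $m\geq0$, and let $z',z''\in[w]$ agree on $[a-m,b+m)$. Change the factors of $A^{b-a}(\sigma^az')$ into those of $A^{b-a}(\sigma^az'')$ one at a time. The change at position $i$ has norm at most $C\theta^{m+\min\{i-a,b-1-i\}}$, and the products on either side of it have norm at most $M$. Summing over $i$,
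\begin{equation}\label{eq:telescope}
\|A^{b-a}(\sigma^az')-A^{b-a}(\sigma^az'')\|\leq CM^2\theta^m.
\end{equation}
No inverse of $A$ occurs in this estimate, which is why bunching is not needed.

Since $\theta\leq\tau^2$, the kernel $K_w$ has size at most $CM^2$, and so $\|L_w\|\leq CM^2$. The case $n=1$ shows that the operators $L_a$ are bounded. For the lower bound, fix $x$ and a unit vector $v\in\R^d$, and define $\xi\in E$ by $\langle\xi(y),f\rangle:=f(x)v$. Then $\|\xi\|\leq1$ and $\pi_yL_w\xi=A^n(x.wy)v$. This proves that $\|L_w\|\geq\omega(w)$.

It remains to construct $\cQ$ and $\cR$. Write $z=\bar x.w\bar y$ and put
\[Q(x):=A^p(x.w\bar y),\qquad D:=A^p(\sigma^pz),\qquad R(y):=A^{n-2p}(\sigma^{2p}(\bar x.wy)).\]
By \eqref{eq:telescope}, $Q$ and $R$ have Lipschitz norm at most $CM^2$. Let $K_0(x,y):=R(y)DQ(x)$. Split $K_w(x,y)$ into the three blocks corresponding to $[0,p)$, $[p,2p)$ and $[2p,n)$. By \eqref{eq:telescope} with $m=p$, these blocks differ from $Q(x)$, $D$ and $R(y)$ respectively by at most $CM^2\theta^p$. Hence $\|K_w-K_0\|\leq CM^4\theta^p$ everywhere.

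When $x$ and $y$ each move by at most $\tau^m$, both $K_w$ and $K_0$ change by at most $CM^4\theta^m$, again by \eqref{eq:telescope}. Their difference therefore changes by at most
\[CM^4\min\{\theta^p,\theta^m\}\leq CM^4\theta^{p/2}\tau^{2m}.\]
So $K_0$ has size at most $CM^4$, and $K_w-K_0$ has size at most $CM^4\theta^{p/2}$. In particular $\|L_w-H_{K_0}\|\leq CM^4\theta^{p/2}$.

Define $\cQ$ and $\cR$ by
\[\zeta\,\cQ\xi:=\langle\xi(w\bar y),\zeta Q(\cdot)\rangle\ \text{ for constant rows }\zeta,\qquad\langle(\cR v)(y),f\rangle:=f(\bar xw)R(y)v.\]
Each has norm at most $CM^2$, and
\[\langle(\cR D\cQ\xi)(y),f\rangle=\langle\xi(w\bar y),f(\bar xw)K_0(\cdot,y)\rangle.\]
This is the formula for $H_{K_0}$ with $\xi(wy)$ replaced by $\xi(w\bar y)$ and $f(xw)$ replaced by $f(\bar xw)$. The functions $y\mapsto\xi(wy)-\xi(w\bar y)$ and $x\mapsto f(xw)-f(\bar xw)$ have Lipschitz norms at most $2\tau^n\|\xi\|$ and $2\tau^n\|f\|$. Two applications of \eqref{eq:trilinear} therefore give
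\[\|H_{K_0}-\cR D\cQ\|\leq CM^4\tau^n\leq CM^4\theta^{p/2},\]
and the required approximation follows. Finally, if $A$ is one-sided then $Q$ is the constant $A^p(z)$, and $w\bar y=z^+$, so $\cQ=A^p(z)\pi_{z^+}$. \qed

\begin{thebibliography}{99}

\bibitem{BKL02} M. Blank, G. Keller and C. Liverani, \emph{Ruelle--Perron--Frobenius spectrum for Anosov maps}, Nonlinearity 15 (2002), 1905--1973.

\bibitem{Boc18} J. Bochi, \emph{Ergodic optimization of Birkhoff averages and Lyapunov exponents}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro 2018, vol. III.

\bibitem{BG19} J. Bochi and E. Garibaldi, \emph{Extremal norms for fiber-bunched cocycles}, J. \'Ec. polytech. Math. 6 (2019), 947--1004.

\bibitem{BM18} J. Bochi and I.\,D. Morris, \emph{Equilibrium states of generalised singular value potentials and applications to affine iterated function systems}, Geom. Funct. Anal. 28 (2018), 995--1028.

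\bibitem{BV17} C. Bocker-Neto and M. Viana, \emph{Continuity of Lyapunov exponents for random two-dimensional matrices}, Ergodic Theory Dynam. Systems 37 (2017), 1413--1442.

\bibitem{Bou01} T. Bousch, \emph{La condition de Walters}, Ann. Sci. \'Ecole Norm. Sup. (4) 34 (2001), 287--311.

\bibitem{Bo74} R. Bowen, \emph{Some systems with unique equilibrium states}, Math. Systems Theory 8 (1974/75), 193--202.

\bibitem{Bo75} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Mathematics 470, Springer, 1975.

\bibitem{BP21} C. Butler and K. Park, \emph{Thermodynamic formalism of $GL_2(\R)$-cocycles with canonical holonomies}, Discrete Contin. Dyn. Syst. 41 (2021), 2141--2166.

\bibitem{BCS22} J. Buzzi, S. Crovisier and O. Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. (2) 195 (2022), 421--508.

\bibitem{CFH08} Y.-L. Cao, D.-J. Feng and W. Huang, \emph{The thermodynamic formalism for sub-additive potentials}, Discrete Contin. Dyn. Syst. 20 (2008), 639--657.

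\bibitem{CPZ19} Y. Cao, Ya. Pesin and Y. Zhao, \emph{Dimension estimates for non-conformal repellers and continuity of sub-additive topological pressure}, Geom. Funct. Anal. 29 (2019), 1325--1368.

\bibitem{Fa88} K.\,J. Falconer, \emph{The Hausdorff dimension of self-affine fractals}, Math. Proc. Cambridge Philos. Soc. 103 (1988), 339--350.

\bibitem{Fa94} K.\,J. Falconer, \emph{Bounded distortion and dimension for non-conformal repellers}, Math. Proc. Cambridge Philos. Soc. 115 (1994), 315--334.

\bibitem{FK11} D.-J. Feng and A. K\"aenm\"aki, \emph{Equilibrium states of the pressure function for products of matrices}, Discrete Contin. Dyn. Syst. 30 (2011), 699--708.

\bibitem{Gu95} L. Gurvits, \emph{Stability of discrete linear inclusion}, Linear Algebra Appl. 231 (1995), 47--85.

\bibitem{Ka04} A. K\"aenm\"aki, \emph{On natural invariant measures on generalised iterated function systems}, Ann. Acad. Sci. Fenn. Math. 29 (2004), 419--458.

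\bibitem{Mo13} I.\,D. Morris, \emph{Mather sets for sequences of matrices and applications to the study of joint spectral radii}, Proc. Lond. Math. Soc. (3) 107 (2013), 121--150.

\bibitem{Mo15} I.\,D. Morris, \emph{Lyapunov-maximising measures for pairs of weighted shift operators}, arXiv:1510.00162 (2015).

\bibitem{Pa20} K. Park, \emph{Quasi-multiplicativity of typical cocycles}, Comm. Math. Phys. 376 (2020), 1957--2004.

\bibitem{Ru78} D. Ruelle, \emph{Thermodynamic formalism}, Addison-Wesley, 1978.

\bibitem{Ru82} D. Ruelle, \emph{Characteristic exponents and invariant manifolds in Hilbert space}, Ann. of Math. (2) 115 (1982), 243--290.

\bibitem{ST00} V.\,S. Shulman and Yu.\,V. Turovskii, \emph{Joint spectral radius, operator semigroups, and a problem of W. Wojty\'nski}, J. Funct. Anal. 177 (2000), 383--441.

\bibitem{Tu99} Yu.\,V. Turovskii, \emph{Volterra semigroups have invariant subspaces}, J. Funct. Anal. 162 (1999), 313--322.

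\end{thebibliography}
\end{document}
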